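\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\K}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\la}{\lambda}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\NH}{\operatorname{NH}}

\begin{document}
\begin{center}
{\large\bf Reconstructing every block from a RoCK block}
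\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip
{\small
\begin{quote}
\noindent{\em Abstract.}
Chuang and Rouquier connect every block of a symmetric group or Ariki--Koike algebra to a RoCK block by a long chain of derived equivalences. We identify the composite. For (cyclotomic) $q$-Schur algebras over any field, it is the mutation of the exceptional collection of Weyl modules from one dominance order to another, with shifts that count hooks.

Consequently, the simple modules, the decomposition matrix and the module category of an arbitrary block can be obtained directly from the Specht modules of a RoCK block. For symmetric groups with abelian defect, the construction takes place in $\fS_p\wr\fS_d$. If one runner of the core is long, it gives a single perverse equivalence with the Brauer correspondent.
\end{quote}}

\section{Introduction}

The proof of Brou\'e's conjecture for symmetric groups has two halves. Chuang and Kessar \cite{CK} found, in each weight $d<p$, a block which is Morita equivalent to the principal block of $\fS_p\wr\fS_d$. Chuang and Rouquier \cite{CR} then used a categorical action of $\widehat{\mathfrak{sl}}_p$ to show that all blocks of weight $d$ are derived equivalent. The special blocks are now called {\bf RoCK blocks}. Evseev and Kleshchev \cite{EK} have described them in arbitrary defect.

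Webster \cite{WebRoCK} extended this picture to other categorical modules over affine Lie algebras. The blocks in an orbit of the affine Weyl group $W$ fall into finitely many {\bf Scopes classes} (after \cite{Sco}), which are governed by the chambers of a hyperplane arrangement, and the RoCK blocks come from the largest chambers. These classes have since been enumerated \cite{CT26,LQ}, and higher level RoCK blocks have been related to cuspidal systems \cite{MNSS}.

The reason for studying RoCK blocks is to learn about the other blocks. This requires knowing where the module category of a given block lies inside the derived category of the RoCK block. So far, the answer has been recursive. The equivalence for one simple reflection is perverse \cite{CRperv}, with a filtration determined by the crystal. The filtration changes from one wall to the next, so one must cross the walls one at a time and construct each intermediate block.

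In this paper, we describe the composite directly. We work with a highest weight categorification $\cO$ of a Fock space (Definition \ref{def:fock}), such as the modules over Schur algebras or cyclotomic $q$-Schur algebras, in any characteristic. The standard objects $\Delta(\la)$ of a weight category $\cO_\nu$ are indexed by a set $\cP_\nu$ of multipartitions, with a dominance order $\leq$. An element $w\in W$ with a chosen reduced word gives:
\begin{enumerate}
\item a Chuang--Rouquier equivalence $\Theta_w\colon D^b(\cO_\nu)\to D^b(\cO_{w\nu})$;
\item a bijection $\cP_\nu\to\cP_{w\nu}$, which permutes the positions of the abacus and usually does not preserve dominance;
\item for each $\la\in\cP_\nu$, the number $\pi_w(\la)$ of hooks of $\la$ whose two ends are put in the opposite order by $w$.
\end{enumerate}
For $I\subset\cP_\nu$, let $\cT_I\subset D^b(\cO_{w\nu})$ be the triangulated subcategory generated by the objects $\Delta(w\mu)$ with $\mu\in I$.

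\begin{itheorem}\label{th:A}
Let $\nu$ be any weight of $\cO$ and let $w\in W$.
\begin{enumerate}
\item For every order ideal $I\subset\cP_\nu$, the functor $\Theta_w$ identifies the derived category of the truncation $\cO_I$ with $\cT_I$.
\item The object $\Theta_w\Delta(\la)$ is the unique object which is left orthogonal to $\cT_{<\la}$ and isomorphic to $\Delta(w\la)[\pi_w(\la)]$ modulo $\cT_{<\la}$.
\item There is a single heart in $D^b(\cO_{w\nu})$ of which every weight category in the orbit $W\nu$ is a perverse tilt.
\end{enumerate}
\end{itheorem}

Part (2) says that $\Theta_w$ is a {\bf mutation} of exceptional collections, in the sense used by Bezrukavnikov \cite{Bez}. Thus the images of standard objects can be described without mentioning the categorical action.

Symmetric groups, Hecke algebras and Ariki--Koike algebras are not quasi-hereditary in general, but their module categories are quotients $\cC$ of such categories $\cO$. Write $S(\la)$ for the Specht module, that is, the image of $\Delta(\la)$.

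\begin{itheorem}\label{th:B}
Let $\cC_\nu$ be any block of a symmetric group, Hecke algebra or Ariki--Koike algebra arising in this way, and let $\cC_{w\nu}$ be a RoCK block in its orbit. The images under $\Theta_w$ of the simple objects of $\cC_\nu$ are obtained from the complexes $S(w\la)[\pi_w(\la)]$ by a finite sequence of cones, prescribed by the order on $\cP_\nu$ alone. Their extension closure is equivalent to $\cC_\nu$, and the decomposition numbers of $\cC_\nu$ are signed counts of the cones.
\end{itheorem}

The procedure is given in Section \ref{sec:simples}. There is no restriction on the level, the defect or the characteristic. In abelian defect, all of its input can be written down in a local subgroup.

\begin{itheorem}\label{th:C}
Let $B$ be a block of a symmetric group in characteristic $p$, of weight $d<p$. Let $g_0<\dots<g_{p-1}$ be the positions of the first gaps on the runners of its core, and let $B_0$ be the principal block of $\fS_p$.
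\begin{enumerate}
\item The category of $B$-modules is equivalent to the subcategory of $D^b(B_0\wr\fS_d)$ produced by this procedure from the explicit induced modules \eqref{eq:Omega}.
\item If $g_{p-1}-g_{p-2}>(d-1)p$, then $B$ is perversely equivalent to its Brauer correspondent.
\end{enumerate}
\end{itheorem}

A RoCK block satisfies the inequality in (2) for every consecutive pair of runners. Here the first $p-1$ runners are arbitrary.

Two earlier results are especially close to Theorem \ref{th:A}. Losev \cite[\S 7]{Los} showed that one Rickard complex performs Ringel duality on the basic subquotients of a highest weight $\mathfrak{sl}_2$-categorification. Proposition \ref{prop:one} is a form of his result; we prove it directly, because our hypotheses on the order are different and we need the precise shift. Webster \cite[\S 5]{WebRou} showed that changing the weighting of a diagrammatic Cherednik algebra acts by mutation. Those functors keep the weight $\nu$ fixed. In characteristic $0$, Theorem \ref{th:A}(2) is what one would expect from his theorem through level--rank Koszul duality, but our proof uses no such duality. The procedure of Theorem \ref{th:B} is modelled on the construction of simple objects under a perverse equivalence in \cite{CRperv,CrR}.

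We should be clear about what is not achieved. The procedure is not a closed formula for decomposition numbers. We give no presentation of the RoCK blocks of higher level, and we do not prove Theorem \ref{th:C}(2) for arbitrary cores.

\section{Background}

\subsection{Multipartitions and abaci}
Fix $e\geq2$, integers $c_1,\dots,c_\ell$, and real numbers $\vartheta_1,\dots,\vartheta_\ell$ which are distinct modulo $\Z$. The box in row $a$ and column $b$ of the $k$th component of a multipartition has {\bf content} $c_k+b-a$. Its {\bf residue} is its content modulo $e$, and its {\bf height} is its content plus $\vartheta_k$. The residues of a multipartition determine a weight of $\widehat{\mathfrak{sl}}_e$ as usual, and $\cP_\nu$ is the finite set of multipartitions of weight $\nu$.

Let $n_t(\la)$ be the number of boxes of $\la$ of height at least $t$. The {\bf dominance order} on $\cP_\nu$ is
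\[\mu\leq\la\iff n_t(\mu)\leq n_t(\la)\text{ for all }t\in\mathbb{R}.\]
It is a partial order, since the multiset of heights determines the multipartition.

The $k$th abacus of $\la$ has beads at the integers $c_k+\la^{(k)}_a-a$ for $a\geq1$, and gaps elsewhere. Moving a bead from $x$ to a gap $y>x$ adds one box of each content $x+1,\dots,y$. A {\bf hook} is a pair $x<y$ consisting of a gap $x$ and a bead $y$ on the same abacus.

The affine Weyl group $W$ acts on $\Z$, with $s_i$ exchanging $z-1$ and $z$ for all $z\equiv i\pmod e$. Acting on all the abaci at once gives bijections $w\colon\cP_\nu\to\cP_{w\nu}$. We put
\[\pi_w(\la)=\#\{\text{hooks }(x,y)\text{ of }\la\mid w(x)>w(y)\}.\]

Fix a residue $i$ and a multipartition, and let $X$ be the set of its addable and removable $i$-boxes. These boxes have distinct heights. Its {\bf $i$-family} consists of the multipartitions $\la_A$, for $A\subset X$, which agree with it outside $X$ and contain exactly the boxes $A$ of $X$. The weight of $\la_A$ pairs with $\alpha_i^\vee$ to give $|X|-2|A|$, and $s_i\la_A=\la_{X\setminus A}$. We write $A'\leq A$ if there is a bijection $A'\to A$ which weakly increases heights.

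\begin{lemma}\label{lem:comb}
Suppose that $w=s_iu$ is longer than $u$.
\begin{enumerate}
\item In any $i$-family, $A'<A$ implies $u^{-1}\la_{A'}<u^{-1}\la_A$.
\item The difference $\pi_w(\la)-\pi_u(\la)$ is the number of removable $i$-boxes of $u\la$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $u$ commutes with translation by $e$, there are integers $a,b$ such that $u^{-1}(z-1)=z+a$ and $u^{-1}(z)=z+b$ for all $z\equiv i$. The hypothesis on lengths says that $a<b$.

Adding a box of height $h$ to $A$ moves a bead of $\la_A$ from some $z-1$ to $z$. It therefore moves a bead of $u^{-1}\la_A$ from $z+a$ to $z+b$, which adds boxes of heights $h+a+1,\dots,h+b$. These heights increase with $h$, proving (1).

The pairs inverted by $w$ are those inverted by $u$, together with the pairs $(z+a,z+b)$. Such a pair is a hook of $\la$ exactly when $(z-1,z)$ is a hook of $u\la$. This proves (2).
\end{proof}

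\subsection{Categorical actions}
Let $\K$ be a field. We use categorical actions as in \cite[\S 2.3]{WebRoCK}. In particular, the functors $E_i$ and $F_i$ are exact and biadjoint, and the nil Hecke algebra $\NH_r$ acts on $E_i^r$ and $F_i^r$ by dots and crossings. We assume that the dots act nilpotently.

\begin{definition}\label{def:fock}
A {\bf Fock space categorification} is a categorical $\widehat{\mathfrak{sl}}_e$-module $\cO=\bigoplus\cO_\nu$ such that:
\begin{enumerate}
\item each $\cO_\nu$ is a split highest weight category over $\K$ with poset $(\cP_\nu,\leq)$;
\item $E_i\Delta(\la)$ and $F_i\Delta(\la)$ have standard filtrations, with one factor for each way of removing an $i$-box from $\la$, respectively adding an $i$-box to $\la$.
\end{enumerate}
\end{definition}

By adjunction, (2) also holds for the costandard objects $\nabla(\la)$. Examples include the classical Schur algebras in characteristic $e$, the $q$-Schur algebras and the cyclotomic $q$-Schur algebras \cite{CR,Los,Wad}, and the diagrammatic Cherednik algebras of \cite{WebRou}. For cyclotomic $q$-Schur algebras one takes $\vartheta_1\gg\dots\gg\vartheta_\ell$, so that the usual dominance order implies ours. This choice is harmless, since each argument below involves only finitely many weights.

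For an order ideal $I\subset\cP_\nu$, let $\cO_I$ be the Serre subcategory generated by the simple objects $L(\la)$ with $\la\in I$. We will use the following standard facts.
\begin{enumerate}
\item[(H1)] Every $Y\in D^b(\cO_\nu)$ is an iterated extension of objects $\Delta(\mu)[n]$, each occurring $\dim\Hom(Y,\nabla(\mu)[n])$ times. If $M$ has a standard filtration and $N$ a costandard filtration, then $\Ext^{>0}(M,N)=0$ and $\dim\Hom(M,N)=\sum_\mu(M:\Delta(\mu))(N:\nabla(\mu))$.
\item[(H2)] For ideals $J\subset I$, the category $\cO_I/\cO_J$ is highest weight with poset $I\setminus J$. The category $D^b(\cO_I)$ is the full subcategory of $D^b(\cO_\nu)$ of complexes with cohomology in $\cO_I$, and is generated by the $\Delta(\la)$ with $\la\in I$.
\end{enumerate}

Throughout, $\cC$ denotes the quotient of $\cO$ by a Serre subcategory, possibly zero, which is stable under all $E_i$ and $F_i$. It is again a categorical module. We write $S(\la)$ and $D(\la)$ for the images of $\Delta(\la)$ and $L(\la)$. The nonzero $D(\la)$ are the simple objects of $\cC$. The Schur functor presents the modules over symmetric groups, Hecke algebras and Ariki--Koike algebras in this form \cite[\S 3.1]{WebRoCK}. For symmetric groups, $S(\la)$ is dual to James's Specht module, and $D(\la)\neq0$ exactly when $\la$ is $p$-restricted.

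\subsection{Rickard complexes}\label{sec:rickard}
Fix $i$ and write $E=E_i$ and $F=F_i$. Let $\tau_r\in\NH_r$ be the product of crossings for the longest permutation. Let $E^{(r)}\subset E^r$ and $F^{(r)}\subset F^r$ be its images, and put $E_{(r)}=E^r/\ker\tau_r$. These are the divided power functors, and we set them equal to zero for $r<0$. The identity of $E^{r+s}$ induces maps
\begin{equation}\label{eq:split}
E^{(r+s)}\hookrightarrow E^{(r)}E^{(s)},\qquad E_{(r)}E_{(s)}\twoheadrightarrow E_{(r+s)},
\end{equation}
which are evidently associative. Write $\Pol_r=\K[z_1,\dots,z_r]$ for the ring of dots and $\Sym_r$ for its symmetric part. Since $\NH_r=\End_{\Sym_r}(\Pol_r)$, we have
\begin{equation}\label{eq:morita}
E^r\cong\Pol_r\otimes_{\Sym_r}E^{(r)}\cong\Hom_{\Sym_r}(\Pol_r,E_{(r)}).
\end{equation}

For $m\in\Z$, let $\Theta^m$ be the complex of functors with $F^{(m+r)}E^{(r)}$ in degree $-r$. Its differential applies the counit $FE\to1$ to the innermost pair. On a weight $\nu$, the {\bf Rickard complex} is $\Theta_i=\Theta^m$ with $m=\alpha_i^\vee(\nu)$. For either sign of $m$, it induces an equivalence $D^b(\cC_\nu)\to D^b(\cC_{s_i\nu})$. This is \cite[Th.\ 6.4]{CR}, with the roles of $E$ and $F$ exchanged; see \cite[\S 5]{Rou} for the nil Hecke formulation. We write $\Theta_w$ for the composite along a chosen reduced word for $w$.

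Now let $m$ be arbitrary, $M\in\cO_\nu$ and $N\in\cO_{\nu-m\alpha_i}$. Adjunction identifies $\Hom(\Theta^mM,N)$ with the complex
\[K(M,N)^r=\Hom(E^{(r)}M,E_{(m+r)}N),\]
whose differential sends $\phi$ to the composite
\[E^{(r+1)}M\hookrightarrow EE^{(r)}M\xrightarrow{E\phi}EE_{(m+r)}N\twoheadrightarrow E_{(m+r+1)}N.\]
The functor $F$ does not appear in this description. Thus $K$ also makes sense in a Serre subquotient which is stable only under $E$.

Following \cite{CRperv}, we call two finite length hearts in a triangulated category {\bf perverse tilts} of each other if their simple objects can be numbered so that, for every $j$:
\begin{enumerate}
\item the first $j$ simple objects of each heart generate the same triangulated subcategory;
\item the two $j$th simple objects are isomorphic up to shift, modulo the subcategory generated by the earlier ones.
\end{enumerate}
A derived equivalence is {\bf perverse} if it relates the two standard hearts in this way.

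\section{Chuang--Rouquier equivalences as mutations}

\subsection{One reflection}
We first show that $\Theta^m$ vanishes when $m$ is too large. Results of this kind are known for the shifted Rickard complexes of singular Soergel bimodules \cite{HRW}. We include a short proof in our setting.

\begin{lemma}\label{lem:vanish}
If $m>\alpha_i^\vee(\nu)$, then $\Theta^mM$ is acyclic for every $M\in\cO_\nu$.
\end{lemma}
\begin{proof}
Let $Y\in D^b(\cO_\nu)$ be nonzero, and choose $a$ maximal with $E^aY\neq0$. A simple subobject $T$ of the lowest cohomology of $E^aY$ satisfies $ET=0$ and $\Hom^*(F^aT,Y)\neq0$. Apply this to objects in the image of the right adjoint of $\Theta^m$. We see that it suffices to prove that $\Theta^mF^aT$ is acyclic whenever $T$ is simple and $ET=0$. We will show that $K(F^aT,N)$ is exact for all $N$.

Let $n=\alpha_i^\vee(\nu)+2a$ be the $\mathfrak{sl}_2$-weight of $T$, and put $b=a+m$. Our hypothesis says that $a+b>n$. We may assume $0\leq b\leq n$, since otherwise the complex is zero. By the theory of minimal categorifications \cite[\S 5.3 and Th.\ 5.24]{CR}, we have $\End(F^jT)=\NH_j/(z_1^n)$, and $E^{a-j}F^aT$ is a summand of a sum of copies of $F^jT$. So we may compute $K$ after applying the functors $\Hom(T,E^j-)$. That is, we may replace $F^aT$ by a module $M$ over $\NH_a/(z_1^n)$, and $N$ by a module over $\NH_b/(z_1^n)$, with $E$ acting by restriction.

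Write $M=\Pol_a\otimes_{\Sym_a}M_0$ and $N=\Hom_{\Sym_b}(\Pol_b,N_0)$, and put $R=\Sym_a\otimes\Sym_b$. Then
\begin{gather*}
K(M,N)^{a-j}=\Hom_R\big(U_j,\Hom_\K(M_0,N_0)\big),\\
U_j=(\Pol_j\otimes\Sym_{b-j})\otimes_{\NH_j}(\Pol_j\otimes\Sym_{a-j}).
\end{gather*}
Here right actions are defined by the anti-involution fixing dots and crossings. The differential comes from the map $U_{j-1}\to U_j$ induced by the inclusions of the two tensor factors.

Let us identify $U_j$. The space $\Pol_j\otimes_{\NH_j}\Pol_j$ is the quotient of $\Pol_j$ by the images of the divided difference operators. This is $\bigwedge^j\K[z]$, a free $\Sym_j$-module of rank one. Let $P,Q\in R[z]$ be the universal monic polynomials of degrees $a$ and $b$. The ring $\Sym_j\otimes\Sym_{a-j}\otimes\Sym_{b-j}$ is the quotient of $R\otimes\Sym_j$ by the conditions that $(z-z_1)\cdots(z-z_j)$ divide both $P$ and $Q$. So $U_j$ is obtained by imposing these conditions on $\bigwedge_R^jR[z]$. The condition for $P$ forces $P(z_1)=0$, so imposing it gives a quotient of $\bigwedge_R^j(R[z]/P)$. Both modules are free over $R$ of rank $\binom aj$, so they are equal. The same holds for $Q$. Hence
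\[U_j={\textstyle\bigwedge_R^j}\big(R[z]/(P,Q)\big),\]
and $U_{j-1}\to U_j$ is exterior multiplication by $1$.

The ring $R$ acts on $\Hom_\K(M_0,N_0)$ through the quotient $\bar R$ in which $P$ and $Q$ divide $z^n$. For $f\in\bar R[z]$, let $\rho(f)$ be the coefficient of $z^{-1}$ in the expansion at infinity of
\[\frac{f\,z^{a+b-1}}{PQ}.\]
Then $\rho(1)=1$. Since $a+b-1\geq n$, the functional $\rho$ kills all multiples of $P$ and of $Q$. Contraction with $\rho$ is therefore a contracting homotopy of $\bar R\otimes_RU_\bullet$, and $K(M,N)$ is exact.
\end{proof}

Fix an $i$-family. For subsets $A,B\subset X$ of any sizes, put
\[K(A,B)=K(\Delta(\la_A),\nabla(\la_B)).\]
The object $E^{(r)}\Delta(\la_A)$ has one standard factor $\Delta(\la_Y)$ for each $Y\subset A$ with $|A\setminus Y|=r$, and similarly for costandards. By (H1),
\begin{equation}\label{eq:dim}
\dim K(A,B)^r=\binom{|A\cap B|}{|A|-r}.
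\end{equation}
Since $\Theta^m\Delta(\la_A)$ is a complex of standardly filtered objects, $K(A,B)$ computes the derived $\Hom$. So Lemma \ref{lem:vanish} says that $K(A,B)$ is exact if $|A|+|B|>|X|$. The next lemma shows that it is enough to have this inequality below some height.

\begin{lemma}\label{lem:segment}
Let $L\subset X$ be the set of boxes of height less than $t$. If $|A\cap L|+|B\cap L|>|L|$, then $K(A,B)$ is exact.
\end{lemma}
\begin{proof}
Put $H=X\setminus L$, $A_L=A\cap L$ and $B_L=B\cap L$. Let $\cO^{\leq k}$ be the Serre subcategory generated by the $L(\mu)$ with $n_t(\mu)\leq k$. In each weight this is the truncation to an ideal, and it is stable under $E$. Thus $E$ and the nil Hecke actions descend to $\cO^k=\cO^{\leq k}/\cO^{\leq k-1}$. Write $\bar K$ for the complex $K$ formed in these subquotients. For $Z\subset H$, put
\[\bar K_Z=\bar K\big(\Delta(\la_{A_L\cup Z}),\nabla(\la_{B_L\cup Z})\big),\qquad\text{formed in }\cO^k\text{ for }k=n_t(\la_Z).\]
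We claim that
\begin{itemize}
\item[$(*)$] $K(A,B)$ has a filtration by subcomplexes whose factors are shifts of the complexes $\bar K_Z$, one for each $Z\subset A\cap B\cap H$.
\end{itemize}

Write $M=\Delta(\la_A)$ and $N=\nabla(\la_B)$. Filter $K(M,N)$ by the subcomplexes of maps whose image lies in $\cO^{\leq k}$. Fix $k$, and put $s=n_t(\la_A)-k$ and $s'=n_t(\la_B)-k$. The $k$th factor is zero unless $s,s'\geq0$, which we now assume. Let $M'$ be the largest quotient of $E^{(s)}M$ in $\cO^{\leq k}$, and let $N'$ be the largest subobject of $E_{(s')}N$ in $\cO^{\leq k}$. Then $M'$ is filtered by the $\Delta(\la_{A_L\cup Z})$ with $Z$ obtained by deleting $s$ elements of $A\cap H$. There is a similar description of $N'$. From \eqref{eq:split} we obtain maps
\begin{equation}\label{eq:compare}
E^{(r)}M\to E^{(r-s)}M',\qquad E_{(r'-s')}N'\to E_{(r')}N.
\end{equation}

The first map induces an isomorphism on $\Hom(-,\nabla(\la_Y))$ whenever $n_t(\la_Y)=k$. Indeed, both spaces are one-dimensional if $Y\subset A$ and $|A\setminus Y|=r$, and are zero otherwise. Take a nonzero map $\psi\colon E^{(r-s)}M'\to\nabla(\la_Y)$, and regard it as a map from $E^{(r-s)}E^{(s)}M$. The ring $\Sym_s$ acts on $M'$, so it preserves the line spanned by $\psi$. Its elements of positive degree act nilpotently, so they kill $\psi$. On the other hand, $\Sym_s$ generates $\Sym_{r-s}\otimes\Sym_s$ over $\Sym_r$, so \eqref{eq:morita} gives
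\[E^{(r-s)}E^{(s)}M=\Sym_s\cdot E^{(r)}M.\]
Hence $\psi$ is nonzero on $E^{(r)}M$, as required.

By (H1) in $\cO^k$, the first map of \eqref{eq:compare} therefore identifies the largest quotient of $E^{(r)}M$ in $\cO^{\leq k}$ with $E^{(r-s)}M'$, as objects of $\cO^k$. The dual argument applies to the second map.

Composition with \eqref{eq:compare} is a map of complexes $K(M',N')[-s]\to K(M,N)$, because \eqref{eq:split} is associative. By the previous paragraph and the dimension formula in (H1), it identifies $\bar K(M',N')[-s]$ with the $k$th factor of our filtration. Now $\bar K$ is exact on standardly filtered objects in its first variable, and on costandardly filtered objects in its second. So we may refine further, using the filtrations of $M'$ and $N'$. In $\cO^k$ the functor $E$ removes only boxes of $L$. Thus the piece given by $\Delta(\la_{A_L\cup Z})$ and $\nabla(\la_{B_L\cup Z'})$ vanishes unless $Z=Z'$. This proves $(*)$.

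Finally, we show by induction on $|Z|$ that every $\bar K_Z$ is exact. The complex $K(A_L\cup Z,B_L\cup H)$ is exact by Lemma \ref{lem:vanish}, since the sizes of these two sets sum to more than $|X|$. By $(*)$, its factors are shifts of $\bar K_Z$ and of the $\bar K_{Z'}$ with $Z'\subsetneq Z$. The latter are exact by induction, so $\bar K_Z$ is exact. Applying $(*)$ to $A$ and $B$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:one}
The object $\Theta_i\Delta(\la_A)$ is an iterated extension of one copy of $\Delta(s_i\la_A)[\,|A|\,]$ and of shifts of objects $\Delta(s_i\la_{A'})$ with $A'<A$. Its class in the Grothendieck group is $(-1)^{|A|}[\Delta(s_i\la_A)]$.
\end{proposition}
\begin{proof}
Only labels in the family of $\la_A$ occur in the terms of $\Theta_i\Delta(\la_A)$. By (H1), it remains to compute the cohomology of $K(A,X\setminus A')$ for $|A'|=|A|$. If this is nonzero, Lemma \ref{lem:segment} gives $|A\cap L|\leq|A'\cap L|$ for every $t$. That is, $A'\leq A$. By \eqref{eq:dim}, the complex is $\K$ in degree $|A|$ when $A'=A$, and it has Euler characteristic zero otherwise.
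\end{proof}

\subsection{Reduced words}
The error terms in Proposition \ref{prop:one} are produced in different blocks, which have different dominance orders. The point is that, along a reduced word, all of them are lower in the order of the block where we started.

\begin{theorem}\label{th:triangular}
Let $\la\in\cP_\nu$ and $w\in W$. Then $\Theta_w\Delta(\la)$ is an iterated extension of one copy of $\Delta(w\la)[\pi_w(\la)]$ and of shifts of objects $\Delta(w\mu)$ with $\mu<\la$ in $\cP_\nu$. Its class is $(-1)^{\pi_w(\la)}[\Delta(w\la)]$.
\end{theorem}
\begin{proof}
We induct on the length of $w$. Write $\Theta_w=\Theta_i\Theta_u$, where $w=s_iu$ is longer than $u$. Let $\mu\in\cP_\nu$, and let $r$ be the number of removable $i$-boxes of $u\mu$. By Proposition \ref{prop:one} and Lemma \ref{lem:comb}(1), the object $\Theta_i\Delta(u\mu)$ is an iterated extension of one copy of $\Delta(w\mu)[r]$ and of shifts of objects $\Delta(w\mu')$ with $\mu'<\mu$. Apply this to each factor of $\Theta_u\Delta(\la)$. The shift of the leading term is given by Lemma \ref{lem:comb}(2), and the class is computed in the same way.
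\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
(1) We induct on $|I|$. Let $\la$ be maximal in $I$ and put $J=I\setminus\{\la\}$. By induction and (H2), the image of $D^b(\cO_I)$ is generated by $\cT_J$ and $\Theta_w\Delta(\la)$. By Theorem \ref{th:triangular}, we may replace the last object by $\Delta(w\la)$.

(2) The isomorphism modulo $\cT_{<\la}$ follows from Theorem \ref{th:triangular}. The orthogonality follows from (1), since $\Ext^*(\Delta(\la),\Delta(\mu))=0$ for $\mu<\la$. The object is unique because a Verdier quotient functor is fully faithful on the left orthogonal of its kernel.

(3) Number $\cP_{w\nu}$ as $\mu_1,\mu_2,\dots$, compatibly with its own dominance order. The objects $\Delta(\mu_j)[-j]$ form a full exceptional collection with no morphisms of degree $\leq0$ between distinct members. They are therefore the simple objects of a heart $\mathcal{H}$ \cite[Lem.\ 3.14]{Mac}, which depends only on $\cO_{w\nu}$ and this numbering. Let $\nu'$ be any weight in the orbit, and choose $w'$ with $w'\nu'=w\nu$. Order the simple objects of both $\mathcal{H}$ and $\Theta_{w'}(\cO_{\nu'})$ by a linear extension of the order on $\cP_{\nu'}$. Parts (1) and (2) for $w'$ show that these hearts are perverse tilts of each other.
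\end{proof}

In particular, the Chuang--Rouquier theorem extends to truncations which need not be preserved by the categorical action.

\begin{corollary}
Let $J\subset I$ be ideals of $\cP_\nu$ such that $wJ$ and $wI$ are ideals of $\cP_{w\nu}$. Then $\cO_I/\cO_J$ and $\cO_{wI}/\cO_{wJ}$ are derived equivalent.
\end{corollary}
\begin{proof}
By (H2), we have $\cT_I=D^b(\cO_{wI})$ and $\cT_J=D^b(\cO_{wJ})$. Apply Theorem \ref{th:A}(1) and pass to Verdier quotients.
\end{proof}

\subsection{Recovering the simple objects}\label{sec:simples}
We now pass to the quotient $\cC$. For $\la\in\cP_\nu$, put
\[Y(\la)=\Theta_w^{-1}S(w\la)[\pi_w(\la)]\in D^b(\cC_\nu).\]

\begin{proposition}\label{prop:Y}
We have $[Y(\la)]=[S(\la)]$ in the Grothendieck group. If $D(\la)\neq0$, it occurs exactly once in the cohomology of $Y(\la)$, and it occurs in degree $0$. Every other composition factor of the cohomology is of the form $D(\mu)$ with $\mu<\la$.
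\end{proposition}
\begin{proof}
The quotient functor is exact and commutes with $\Theta_w$, so we may assume that $\cC=\cO$. The class is given by Theorem \ref{th:triangular}. By Theorem \ref{th:A}, the object $Y(\la)$ is isomorphic to $\Delta(\la)$, and hence to $L(\la)$, modulo $D^b(\cO_{<\la})$.
\end{proof}

We define objects $X(\la)\in D^b(\cC_{w\nu})$ by induction on the order of $\cP_\nu$. Suppose that $X(\mu)$ is known for all $\mu<\la$.
\begin{enumerate}
\item {\bf Start from a Specht module:} Set $X=S(w\la)[\pi_w(\la)]$.
\item {\bf Remove quotients:} If there is a nonzero map $X\to X(\mu)[n]$ with $\mu<\la$ and $n\leq0$, choose one with $n$ minimal, and replace $X$ by its cone shifted by $[-1]$. Repeat until there is no such map.
\item {\bf Remove subobjects:} If there is a nonzero map $X(\mu)[n]\to X$ with $\mu<\la$ and $n\geq0$, choose one with $n$ maximal, and replace $X$ by its cone. Repeat until there is no such map, and call the result $X(\la)$.
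\end{enumerate}
Let $m_{\la\mu}^n$ be the number of cones taken with the object $X(\mu)[n]$. The following is the precise form of Theorem \ref{th:B}.

\begin{theorem}\label{th:algorithm}
For any $\nu$ and $w$, and any choices of maps, this procedure terminates with $X(\la)\cong\Theta_wD(\la)$. The extension closure of the objects $X(\la)$ is equivalent to $\cC_\nu$. For $\mu<\la$ with $D(\mu)\neq0$, we have
\[[S(\la):D(\mu)]=\sum_n(-1)^nm^n_{\la\mu}.\]
\end{theorem}
\begin{proof}
Apply $\Theta_w^{-1}$. By induction, the procedure then starts from $Y(\la)$ and uses maps to and from shifts of the $D(\mu)$ with $\mu<\la$. We call these the lower simples.

Suppose that the current complex has its top cohomology in degree $k>0$. By Proposition \ref{prop:Y}, this cohomology has a lower simple quotient, so the minimal $n$ in step (2) is $-k$. If there is no cohomology in positive degrees, only $n=0$ is possible. In either case, the chosen map is a surjection from the top cohomology onto a lower simple. Its effect is to delete that one composition factor. So step (2) terminates, with a complex in degrees $\leq0$ whose $H^0$ has no lower simple quotient.

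Dually, each pass through step (3) deletes one lower simple subobject from the bottom cohomology. It terminates with an object of $\cC_\nu$ which has no lower simple subobject, and still has no lower simple quotient. If $D(\la)=0$, this object is zero. Otherwise its head and socle are both $D(\la)$, which occurs only once in it, so it is $D(\la)$.

The category $\cC_\nu$ is the extension closure of its simple objects in $D^b(\cC_\nu)$. Finally, a cone taken with $D(\mu)[n]$ subtracts $(-1)^n[D(\mu)]$ from the class of the complex, and the initial class is $[S(\la)]$.
\end{proof}

\section{Examples}

\subsection{Level 1}
Let $\K$ have characteristic $p=e$, and let $B$ be a block of $\K\fS_n$ of weight $d$. The runners of the abacus are the residue classes modulo $p$. Let $g_0<\dots<g_{p-1}$ be the first gaps on the runners of the core of $B$, and call the runner containing $g_j$ the $j$th runner. A partition $\la$ in $B$ is determined by its quotient $(\la^0,\dots,\la^{p-1})$, read from the runners in this order.

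Let $w\in W$ translate the $j$th runner by $pM_j$, where $M_0\ll\dots\ll M_{p-1}$ and $\sum M_j=0$. Then $w$ carries $B$ to a RoCK block and preserves quotients. Moreover, $\pi_w(\la)$ is equal to
\[\pi(\la)=\#\{\text{hooks of }\la\text{ whose gap is on a later runner than their bead}\}.\]
Theorem \ref{th:algorithm} applies for all $d$. Through \cite{EK}, it constructs the category of $B$-modules inside the derived category of a Turner double.

Now assume that $d<p$. Let $H_j$ be the Specht module of $\fS_p$ for the partition $(j+1,1^{p-1-j})$. Let $V_j$ be the simple $\fS_{d_j}$-module, where $d_j=|\la^j|$, labelled by $\la^j$ for $j$ even and by its transpose for $j$ odd. Put
\begin{equation}\label{eq:Omega}
\Omega(\la)=\operatorname{Ind}_{\bigotimes_jB_0\wr\fS_{d_j}}^{B_0\wr\fS_d}\ \bigotimes_{j=0}^{p-1}\big(H_j^{\otimes d_j}\otimes V_j\big).
\end{equation}
By Chuang--Kessar \cite{CK} and Chuang--Tan \cite{CT03}, there is a Morita equivalence from the RoCK block to $B_0\wr\fS_d$ which sends $S(w\la)$ to $\Omega(\la)$. (We have dualized their statement to match our convention for Specht modules.)

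\begin{proof}[Proof of Theorem \ref{th:C}]
Part (1) is Theorem \ref{th:algorithm}, with the starting objects $\Omega(\la)[\pi(\la)]$.

For (2), let $G=C_p\rtimes C_{p-1}$. The Brauer correspondent of $B$ is Morita equivalent to $\K G\wr\fS_d$. The algebra $B_0$ is a Brauer line with simple modules $D_0,\dots,D_{p-2}$ and projective covers $P_j$. We have $H_0=D_0$, and for $1\leq j\leq p-2$ the module $H_j$ has length two, with head $D_j$ and socle $D_{j-1}$. Consider the complexes
\[T_j=(P_j\to P_{j+1}\to\dots\to P_{p-2}),\qquad0\leq j\leq p-2,\]
with nonzero differentials and with $P_a$ in degree $a$. Up to shift, their sum is dual to Rickard's tilting complex \cite[Th.\ 4.2]{Ric}. Its endomorphism algebra is the Brauer star $\K G$.

For $k\leq p-2$, the complex $\Hom(T_j,H_k)$ is zero if $j>k$, is one-dimensional if $j=k$, and consists of an isomorphism between two lines if $j<k$. So the resulting equivalence $D^b(B_0)\to D^b(\K G)$ sends $H_0,\dots,H_{p-2}$ to shifts of the $p-1$ simple modules. Since $d<p$, its $d$th tensor power gives an equivalence for the wreath products \cite[Th.\ 4.3]{Mar}. This sends the modules $\Omega(\la)$ with $\la^{p-1}=\emptyset$ to shifts of the simple $\K G\wr\fS_d$-modules, each occurring once.

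We claim that $\la$ is $p$-restricted if and only if $\la^{p-1}=\emptyset$. Suppose that $k=|\la^{p-1}|>0$. Then the last runner has a gap $x$ with a bead at $x+p$, and $x\geq g_{p-1}-kp$. Every bead on another runner lies at a position at most
\[g_{p-2}+(d-k-1)p<g_{p-1}-kp.\]
So $x,\dots,x+p-1$ are all gaps, and $\la$ is not $p$-restricted. The converse follows by counting, since derived equivalent algebras have the same number of simple modules.

The composite equivalence $D^b(\K G\wr\fS_d)\to D^b(B)$ therefore sends the simple modules to shifts of the objects $Y(\la)$ with $D(\la)\neq0$. By Proposition \ref{prop:Y}, it is perverse for any linear extension of the dominance order.
\end{proof}

For a small example, take the principal block of $\fS_6$ with $p=3$, so that $d=2$ and $(g_0,g_1,g_2)=(0,1,2)$. The input to the procedure, listed compatibly with dominance, is:
\[\begin{array}{c|ccccccccc}
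\la&1^6&21^4&2^3&31^3&321&3^2&41^2&51&6\\\hline
\la^0&1^2&&1&&1&&2&&\\
\la^1&&1^2&1&&&1&&2&\\
\la^2&&&&1^2&1&1&&&2\\\hline
\pi(\la)&0&1&1&2&1&1&2&1&0
\end{array}\]
The first object is the one-dimensional module $X(1^6)=\Omega(1^6)$. There is no nonzero homomorphism from it to $\Omega(21^4)$, but there is a one-dimensional $\Ext^1$. This gives a map $X(1^6)\to\Omega(21^4)[1]$, whose cone is $X(21^4)$. So we recover $[S(21^4):D(1^6)]=1$, although the corresponding decomposition number in the RoCK block is zero.

\subsection{Ariki--Koike algebras}
Now let $\ell$ be arbitrary. Let $\cC$ be the sum of the module categories of the Ariki--Koike algebras whose parameter $q$ has order $e$ and whose cyclotomic parameters are $q^{c_1},\dots,q^{c_\ell}$. Fix a block $\cC_\nu$ and any ordering of the $e$ runners. Let $w$ translate the $j$th runner of every abacus by $eM_j$, with $M_0\ll\dots\ll M_{e-1}$ and $\sum M_j=0$. This is a stretching in the sense of \cite[\S 4.2]{WebRoCK}, and $\cC_{w\nu}$ is RoCK.

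As in level 1, the number $\pi_w(\la)$ counts the hooks whose gap is on a later runner than their bead, now summed over the components of $\la$. Theorem \ref{th:algorithm} then recovers $\cC_\nu$ from the Specht modules of $\cC_{w\nu}$. Taking $\cC=\cO$ instead recovers the corresponding block of the cyclotomic $q$-Schur algebra from the Weyl modules of its RoCK block. In higher level an orbit can contain several RoCK Scopes classes. Since Theorem \ref{th:algorithm} holds for every $w$, any one of them can be used to reconstruct the whole orbit.

\end{document}
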